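\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ESp}{\mathrm{ESp}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Um}{\mathrm{Um}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
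\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hc}{(\mathbf{H}_c)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title[Optimal injective stability]{Optimal injective stability for relative $\mathrm{K_1Sp}$-groups of arbitrary affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an affine algebra of dimension $d$ over a perfect field of cohomological dimension $c$, and let $I\subset R$ be an ideal. We prove that $\Sp_{2n}(R,I)/\ESp_{2n}(R,I)$ injects into $\mathrm{K_1Sp}(R,I)$ whenever $n\ge2$ and $2n\ge d+\min\{c,3\}-2$. Neither $R$ nor $R/I$ is assumed to be regular, and the characteristic is arbitrary. Real algebras without real points obey the bound for $c=0$, and the bound $2n\ge d+1$ holds for all Noetherian rings. Examples show that the bound is optimal for every $n\ge2$ and every $c$. As an application, stably free modules of rank $d-1$ are free over every affine algebra of dimension $d\ge6$ over an algebraically closed field.
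\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $R$ be a Noetherian ring of dimension $d$ and let $I\subset R$ be an ideal. Bass--Milnor--Serre \cite{BMS} showed that a stably elementary matrix in $\SL_r(R,I)$ is elementary once $r$ is large compared with $d$, and Vaserstein \cite{Va} proved that $r\ge\max\{3,d+2\}$ is enough. The symplectic form of the problem is to decide for which $n$ the map
\begin{equation}\label{stab}
\Sp_{2n}(R,I)/\ESp_{2n}(R,I)\longrightarrow \mathrm{K_1Sp}(R,I)
\end{equation}
is injective.

For smooth affine algebras the answer depends on the base field. The linear bound was lowered by Rao--van der Kallen \cite{RvdK} over perfect $C_1$ fields, and again by Fasel--Rao--Swan \cite{FRS} over algebraically closed fields. Symplectic analogues were found by Basu, Chattopadhyay and Rao \cite{BR,CR,BCR}. Gupta \cite{Gu} and Banerjee \cite{Ban} treated principal ideals, and the related problem of symplectic completion was studied further in \cite{Sy,SS}. The closest predecessor of this article is the work of Banerjee--Chakraborty \cite[Theorem 1.1]{BC}. They assume that $R$ is smooth over an infinite field of characteristic different from $2$, that $R/I$ is regular, and that $n\ge3$.

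We remove these assumptions and determine the optimal bounds. To treat real and nonreal base fields together, we say that $R$ \emph{satisfies $\Hc$} if
\begin{quote}
$R$ is an affine algebra over a perfect field $k$ with $\cd k(\sqrt{-1})\le c$, and no residue field of $R$ is formally real.
\end{quote}
Every affine algebra over a perfect field of cohomological dimension at most $c$ satisfies $\Hc$. By the Artin--Lang theorem, a real affine algebra without real points satisfies $(\mathbf H_0)$. Our main result is proved in Section~\ref{s:main}.

\begin{theorem}\label{main}
Let $R$ be a Noetherian ring of dimension $d$, let $I\subset R$ be any ideal, and let $n\ge2$.
\begin{enumerate}
\item If $2n\ge d+1$, then \eqref{stab} is injective.
\item If $R$ satisfies $\Hc$ and $2n\ge d+c-2$, then \eqref{stab} is injective.
\item If $R$ satisfies $\Hc$ and $r\ge\max\{5,d+c-1\}$, then the map from $\SL_r(R,I)/\E_r(R,I)$ to $\mathrm{SK}_1(R,I)$ is injective.
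\item If $2n\ge d+1$, then \eqref{stab} is injective for the pair $(R[T,T^{-1}],I[T,T^{-1}])$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
Let $0\le c\le3$ and $k=\mathbb C(x_1,\dots,x_c)$. For every $n\ge2$ there is a smooth affine $k$-algebra $R$ of dimension $d$, with $2n=d+c-3$, such that
\[
\Sp_{2n}(R)\cap\ESp_{2n+2}(R)\ne\ESp_{2n}(R).
\]
For every $r\ge5$ there is one with $r=d+c-2$ such that $\SL_r(R)\cap\E_{r+1}(R)\neq\E_r(R)$.
\end{theorem}

Counterexamples persist under polynomial extension. So, for $n\ge2$, the map \eqref{stab} is injective for all $d$-dimensional algebras satisfying $\Hc$ \emph{if and only if}
\[
2n\ge d+\min\{c,3\}-2 .
\]
The lower bounds on $2n$ compare with the earlier ones as follows.
\begin{center}
\smallskip
\begin{tabular}{l|c|c}
base field & \cite{BC}, $R$ and $R/I$ regular & here, all $R$ and $I$\\ \hline
no condition on $\cd$ & $d+1$ & $d+1$\\
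perfect, $\cd\le2$ & $d+1$ & $d$\\
perfect $C_1$ & $d$ & $d-1$\\
$\mathbb R$, no real points & $d$ & $d-2$\\
algebraically closed & $d-1$, if $d!$ is invertible & $d-2$
\end{tabular}
\smallskip
\end{center}
In particular, the bound does fall to $d-1$ over perfect fields of cohomological dimension one, which was left open in the introduction of \cite{Gu}. That paper also contains examples of non-injectivity, derived from Mohan Kumar's stably free modules \cite{MK}. Our examples use Mohan Kumar's hypersurfaces and a Chern class computation that works in every rank. We do not treat $r=3,4$ in the linear case, and over imperfect fields we prove only (1) and (4).

\subsection{Loops of unimodular rows}
Following \cite{RvdK}, one attaches to a matrix that becomes elementary in size $m$ a loop of unimodular rows of length $m$. This is a row $v(t)$ over $R[t]$ with $v(0)=v(1)=e_1$. The earlier proofs complete $v(t)$ by a cancellation theorem in dimension $d+1$, and so lose one dimension. We work instead with the group of homotopy classes of such loops, and prove that it is uniquely divisible when $R$ is smooth and $m\ge\max\{6,d+c\}$. As in \cite{Su84,FRS}, divisibility is then combined with Suslin's theorem on factorial rows. Away from the characteristic we compare with \'etale cohomology slice by slice, as in \cite{Le14,BEO}. At the characteristic we use Frobenius.

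\subsection{Singular rings and arbitrary ideals}
The excision algebra turns the relative problem into an absolute one over a singular ring. For such rings Vorst's theorem fails, and we do not use a relative form of it. We use Steinberg groups to define a fundamental group $U_1(A)$ of unimodular rows over any ring $A$. It fits into a Mayer--Vietoris sequence, and it is unchanged when one divides by an ideal in the Jacobson radical. This allows an induction on the dimension of the singular locus. It also allows us to replace $A$ by the henselization of a polynomial ring along $\Spec A$, a device familiar from stable $\K$-theory (see \cite[Appendix A]{EHKSY}).

\subsection{Application: stably free modules over singular algebras}
The same induction completes unimodular rows.

\begin{theorem}\label{completion}
Let $R$ have dimension $d$ and satisfy $\Hc$, let $I$ be an ideal, and let $m\ge\max\{6,d+c\}$. Then $\Um_m(R,I)=e_1\SL_m(R,I)$, and $\Um_m(R,I)=e_1\Sp_m(R,I)$ if $m$ is even. In particular, if $c=0$ and $d\ge6$, then stably free $R$-modules of rank $d-1$ are free.
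\end{theorem}

The last assertion was known for normal algebras over an algebraically closed field in which $(d-1)!$ is invertible \cite{FRS}. See \cite[Theorem 4.13]{BFL} for normal real algebras.

\subsection{Layout of the article}
Section~\ref{s:pre} lists the results that we quote. The group $U_1$ is constructed in Section~\ref{s:U}. Sections~\ref{s:smooth} and~\ref{s:sing} prove the divisibility statements for smooth and for singular algebras. Theorems~\ref{main}, \ref{sharp} and \ref{completion} are proved in Sections~\ref{s:main}, \ref{s:sharp} and \ref{s:app}.

\subsection{Convention}
Rings are commutative but need not be Noetherian. We write $\rS(r,-)$ for $\SL_r$ ($r\ge3$) or $\Sp_r$ ($r\ge4$ even), and $\E(r,-)$ for its elementary subgroup. We fix $m\ge6$, even in the symplectic case. We put $m'=m-1$ in the linear case and $m'=m-2$ in the symplectic case. Let $Q=\A^m\setminus0$, pointed at $e_1$, so that $Q(A)=\Um_m(A)$, and let $\rho:\rS(m)\to Q$ be the first row. Finally, we put $N=4\,(m-1)!$ and define the \emph{power map}
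\[
\psi:Q\to Q,\qquad (v_1,\dots,v_m)\mapsto(v_1^N,v_2,\dots,v_m).
\]

\section{Preliminaries}\label{s:pre}

\subsection{Excision algebras and henselian pairs}
Let $R$ be Noetherian and let $D=R\times_{R/I}R\cong R\oplus I$. This ring is finite over $R$, and $\Spec D$ is the union of two copies of $\Spec R$. So $\dim D=\dim R$, and $D$ satisfies $\Hc$ if $R$ does. The following reduction is standard; compare \cite{Gu,BC}.

\begin{lemma}\label{double}
If $\rS(m',D)\cap\E(m,D)=\E(m',D)$, then $\rS(m',R,I)\cap\E(m,R,I)=\E(m',R,I)$. If $\Um_m(D)=e_1\rS(m,D)$, then $\Um_m(R,I)=e_1\rS(m,R,I)$.
\end{lemma}

\begin{proof}
The diagonal splits the first projection $D\to R$. Hence the kernel of $\E(r,D)\to\E(r,R)$ is $\E(r,D,0\times I)$, and $\alpha\in\rS(r,R,I)$ lies in $\E(r,R,I)$ exactly when $(1,\alpha)$ lies in $\E(r,D)$. This gives the first assertion. For the second, if $(e_1,v)=e_1(\alpha_1,\alpha_2)$, then $v=e_1\alpha_1^{-1}\alpha_2$.
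\end{proof}

Let $\Lambda$ be $\Z$ or a perfect field. A $\Lambda$-algebra is \emph{ind-smooth} if it is a filtered colimit of smooth ones. Any $\Lambda$-algebra $A$ can be written as $B/J$ with $B$ ind-smooth and $(B,J)$ a henselian pair: present $A$ as a quotient of a polynomial ring and henselize. We call $B$ an \emph{ambient ring} of $A$. The map $\rS(r,B)\to\rS(r,A)$ is onto because $\rS(r)$ is smooth. Its kernel is elementary by Gaussian elimination, because $J$ lies in the Jacobson radical. Thus
\begin{equation}\label{ambient}
\rS(r,B)/\E(r,B)\cong\rS(r,A)/\E(r,A).
\end{equation}

\subsection{Steinberg groups}
Let $\K_2(r,A)$ be the kernel of $\phi:\St_r(A)\to\E_r(A)$. Write $A[\Delta^n]=A[t_0,\dots,t_n]/(\sum t_i-1)$. For fixed $r$, let $\Gamma_n(A)$ be the kernel of the evaluation $\St_r(A[\Delta^n])\to\St_r(A)$ at a chosen vertex. We write elements of $\Gamma_1(A)$ as $x(T)\in\St_r(A[T])$ with $x(0)=1$.

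\begin{theorem}\label{steinberg}
Let $r\ge5$ and let $A$ be a ring.
\begin{enumerate}
\item $\St_r(A)$ is the universal central extension of the normal subgroup $\E_r(A)$ of $\SL_r(A)$ \cite{vdK77}.
\item Let $f\in A$. If $x\in\Gamma_1(A_f)$, then $x(f^jT)$ lifts to $\Gamma_1(A)$ for large $j$. If $x\in\Gamma_1(A)$ becomes trivial over $A_f$, then $x(f^jT)=1$ for large $j$ \textup{(\cite[\S2]{Tu}; see also \cite[\S2]{LS})}.
\item If $J$ lies in the Jacobson radical of $A$, then the kernel of $\K_2(r,A)\to\K_2(r,A/J)$ is generated by the Dennis--Stein symbols $\langle a,b\rangle$ with $a$ or $b$ in $J$ \cite[\S2]{SD}.
\item If $A$ is Noetherian and $r\ge\dim A+2$, then $\K_2(r,A)\to\K_2(r+1,A)$ is onto and $\SL_r(A)\cap\E_{r+1}(A)=\E_r(A)$ \cite{Va,ST}.
\end{enumerate}
\end{theorem}

\subsection{Homotopy invariance}
For a scheme $Y$, let $\Sing Y(A)$ be the simplicial set $Y(A[\Delta^\bullet])$.

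\begin{theorem}\label{hi}
Let $B$ be ind-smooth over $\Lambda$.
\begin{enumerate}
\item Every $\rS(r)$-torsor over $B[\Delta^n]$ is extended from $B$ \cite[\S3.3]{AHW}.
\item $\rS(r,B[\Delta^n])=\E(r,B[\Delta^n])\,\rS(r,B)$ \textup{(\cite{Vo}, \cite[Theorem 1.5]{St})}.
\item If $\Lambda$ is a field and $r\ge5$, then $\K_2(r,B[\Delta^n])=\K_2(r,B)$ \cite[Theorem 1.1]{LSV}.
\item If $B$ is smooth over a field and $Y$ is $\rS(r)$ or $Q$, then $\Sing Y(B)$ is the space of maps from $\Spec B$ to $Y$ in motivic homotopy theory \cite[\S4]{AHW}.
\end{enumerate}
\end{theorem}

By (1), the orbit of $e_1$ under the simplicial group $\Sing\rS(m)(B)$ is a union of components of $\Sing Q(B)$. The stabilizer of $e_1$ is, as a scheme, the product of $\rS(m')$ and an affine space. Using (2) to compute $\pi_0$, we get an exact sequence
\begin{equation}\label{les}
\pi_1\Sing\rS(m)(B)\xrightarrow{\ \rho\ }\pi_1\Sing Q(B)\to\frac{\rS(m',B)}{\E(m',B)}\to\frac{\rS(m,B)}{\E(m,B)} .
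\end{equation}

\subsection{Motivic spectra}\label{ss:mot}
Let $k$ be a perfect field and let $\TT=\A^1/\Gm\simeq\PP^1$. We use the categories $\SH^{S^1}(k)$ and $\SH(k)$ of $S^1$-spectra and $\TT$-spectra, and the forgetful functor $\omega^\infty:\SH(k)\to\SH^{S^1}(k)$. We write $E(X)$ for the spectrum of sections of $E$ over $X$, and $E/\ell$ for the cone of multiplication by $\ell$. A spectrum is \emph{$r$-connective} if its homotopy sheaves vanish below degree $r$. It is \emph{$q$-effective} if it lies in the localizing subcategory generated by the $\Gm^{\wedge q}\wedge Y_+$ with $Y$ smooth. The $q$-effective cover and the $q$-th slice are denoted by $f_q$ and $s_q$. We need the following facts.

\begin{enumerate}
\item[(M1)] The $q$-effective $r$-connective spectra are those built from the $S^r\wedge\Gm^{\wedge q}\wedge Y_+$ by colimits and extensions. They define a $t$-structure on $q$-effective spectra, and $f_q$ preserves connectivity \cite[\S6]{BY}.
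\item[(M2)] The functor $\omega^\infty$ commutes with $f_q$, and $s_0\mathbf 1=s_0\MGL=H\Z$ \cite{Le08,BE}.
\item[(M3)] For $q\ge3$, the functor $\omega^\infty$ is an equivalence between the hearts of the two $t$-structures in (M1) \cite[\S4]{Ba}.
\item[(M4)] Let $X$ be smooth and connected of dimension $d$, with function field $L$. There is a spectral sequence $H^a_{\mathrm{Zar}}(X,\underline\pi_{i+a}E)\Rightarrow\pi_iE(X)$, and sections of $\underline\pi_jE$ are detected at the generic point \cite{Mo}. Hence a composite of $d+1$ maps, each zero on $\pi_j(-)(L)$ for $i\le j\le i+d$, is zero on $\pi_i(-)(X)$.
\item[(M5)] One has $Q\simeq S^{m-1}\wedge\Gm^{\wedge m}$, with first nonzero homotopy sheaf $\underline\pi_{m-1}Q=\mathbf K^{MW}_m$. The ring of pointed self-maps of $Q$ is $\GW(k)$, and raising one coordinate to the power $2j$ has class $jh$, where $h=1+\langle-1\rangle$. The fibre of $Q\to\Omega^\infty_{S^1}\Sigma^\infty_{S^1}Q$ has no homotopy sheaves below degree $2m-3$ \cite{Mo}.
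\end{enumerate}

We use (M3) in the following way. Let $q\ge3$, and suppose that $\pi_i(E/\ell)(X)=0$ for all $q$-effective $r$-connective $\TT$-spectra $E$. Then the same holds for all $q$-effective $r$-connective $S^1$-spectra. Indeed, their Postnikov layers come from such $\TT$-spectra, and by (M4) only finitely many layers contribute.

\section{A fundamental group of unimodular rows}\label{s:U}

In this section we extend $\pi_1\Sing Q$ and $\pi_2\Sing Q$ from smooth algebras to all rings. Let $r\ge5$. By Theorem~\ref{steinberg}(1), conjugation by $\SL_r(A)$ lifts uniquely to an action on $\St_r(A[\Delta^n])$. By uniqueness, the action is compatible with ring homomorphisms and with stabilization.

\begin{definition}
Let $\cG_r(A)$ be the simplicial group given by
\[
\cG_r(A)_n=\bigl(\St_r(A[\Delta^n])\rtimes\SL_r(A)\bigr)\big/\{(x^{-1},\phi(x)):x\in\St_r(A)\}.
\]
Let $\cQ(A)$ be the homotopy quotient of $\cG_m(A)$ by the left action of $\cG_{m-1}(A)$. For $i=1,2$ we put $U_i(A)=\pi_i\cQ(A)$.
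\end{definition}

The choice of a vertex identifies $\cG_r(A)_n$ with $\Gamma_n(A)\rtimes\SL_r(A)$. The space $\Omega\cQ(A)$ is the homotopy fibre of $\cG_{m-1}(A)\to\cG_m(A)$. There are natural maps $\cG_r(A)\to\Sing\SL_r(A)$ and $\cQ(A)\to\Sing Q(A)$, and all these functors commute with filtered colimits.

\begin{lemma}\label{compare}
\begin{enumerate}
\item $\pi_0\cG_r(A)=\SL_r(A)/\E_r(A)$ and $\pi_1\cG_r(A)=\K_2(r,A)$.
\item If $B$ is ind-smooth over a perfect field, then $U_i(B)=\pi_i\Sing Q(B)$.
\item If $B$ is ind-smooth over $\Z$, then $U_1(B)\to\pi_1\Sing Q(B)$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The identity component of $\cG_r(A)$ is $\St_r(A[\Delta^\bullet])/\K_2(r,A)$. So it is enough to recall why the connected group $\St_r(A[\Delta^\bullet])$ is simply connected (cf.\ \cite{LSV}). As $\St_r$ preserves finite products, a loop is an element of the kernel of $\St_r(A[t])\to\St_r(A[t]/(t^2-t))$. This kernel is generated by conjugates of elements $x_{ij}((t^2-t)a(t))$. Each of these is contracted by replacing $a(t)$ with $s\,a(t)$.

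(2), (3) By Theorem~\ref{hi}(2), the map $\cG_r(B)\to\Sing\SL_r(B)$ is onto. Over a field it is an isomorphism, by Theorem~\ref{hi}(3). In both cases it is bijective on vertices, so its kernel is connected, and it is bijective on $\pi_0$ and onto on $\pi_1$. Now compare with the fibration that gave \eqref{les}.
\end{proof}

The next lemma is a form of Quillen patching.

\begin{lemma}\label{patch}
Let $f,g\in A$ be comaximal. Then $\Gamma_n(A)=\Gamma_n(A_f)\times_{\Gamma_n(A_{fg})}\Gamma_n(A_g)$, and every element of $\Gamma_n(A_{fg})$ is a product of an element from $\Gamma_n(A_f)$ and one from $\Gamma_n(A_g)$.
\end{lemma}

\begin{proof}
Let $n=1$. For $x(T)$ in any of the groups involved, put $y(S,T)=x(S+T)x(S)^{-1}$. This lies in the corresponding group for $A[S]$. Take $j$ large, and $a\in(f^j)$, $b\in(g^j)$ with $a+b=1$. Then
\[
x(T)=y(aT,bT)\,x(aT).
\]
We apply Theorem~\ref{steinberg}(2) to $x(aT)$ and to $y(S,bT)$. If $x\in\Gamma_1(A_{fg})$, then the first factor comes from $A_f$ and the second from $A_g$. If $x\in\Gamma_1(A)$ is trivial over $A_f$ and over $A_g$, then both factors are trivial.

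Now let $x=(x_1,x_2)$ lie in the fibre product. For large $i$, the element $x_1(f^iT)$ lifts to some $z\in\Gamma_1(A)$. The elements $z$ and $x_2(f^iT)$ agree over $A_{fg}$, so they agree over $A_g$ after a further dilation. Hence $x(aT)$ comes from $A$. In the same way $y(S,bT)$ comes from $A[S]$, and so $x$ comes from $A$.

For general $n$, identify $A[\Delta^n]$ with $A[t_1,\dots,t_n]$, the chosen vertex being the origin. The maps $x(t)\mapsto x(Tt)$ and $z(t,T)\mapsto z(t,1)z(0,1)^{-1}$ make the set $\Gamma_n(A)$ a natural retract of $\Gamma_1(A[\Delta^n])$. This gives the first assertion. For the second, factor $x(Tt)$ and put $T=1$. We get $x=x_1x_2$, with $x_1$ over $A_f$, $x_2$ over $A_g$, and $x_1(0)x_2(0)=1$. Then $x=(x_1x_1(0)^{-1})(x_2(0)^{-1}x_2)$.
\end{proof}

\begin{proposition}\label{mv}
Let $S_1,S_2\subset A$ be multiplicative sets such that each element of $S_1$ is comaximal with each element of $S_2$. Let $A_1,A_2,A_{12}$ be the localizations at $S_1,S_2,S_1S_2$. Then $\Omega\cQ(A)$ is the homotopy fibre product of $\Omega\cQ(A_1)$ and $\Omega\cQ(A_2)$ over $\Omega\cQ(A_{12})$. In particular, there is a natural exact sequence of groups
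\[
U_2(A_{12})\xrightarrow{\ \partial\ }U_1(A)\longrightarrow U_1(A_1)\times_{U_1(A_{12})}U_1(A_2)\longrightarrow1 .
\]
\end{proposition}

\begin{proof}
It suffices to prove the first assertion for $\cG_r$ in place of $\Omega\cQ$. By a limit argument we may take $A_1=A_f$ and $A_2=A_g$. Let $\cG_r(A_f)\times\cG_r(A_g)$ act on $\cG_r(A_{fg})$ by $(x,y)z=xzy^{-1}$. By Lemma~\ref{patch}, the stabilizer of $1$ is $\cG_r(A)$, and a simplex lies in the orbit of $1$ as soon as one of its vertices does. So the orbit is a union of components. Therefore $(x,y)\mapsto xy^{-1}$ is a Kan fibration with fibre $\cG_r(A)$. The homotopy fibre of this map is the homotopy fibre product in question.
\end{proof}

\begin{proposition}\label{radical}
Let $J$ be an ideal in the Jacobson radical of a ring $B$. Then $U_1(B)\to U_1(B/J)$ is bijective and $U_2(B)\to U_2(B/J)$ is surjective.
\end{proposition}

\begin{proof}
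The map $\cG_r(B)\to\cG_r(B/J)$ is onto; let $\cK_r$ be its kernel. The homotopy fibre of $\cQ(B)\to\cQ(B/J)$ is the homotopy quotient of $\cK_m$ by $\cK_{m-1}$. We show that it is simply connected. The vertices of $\cK_r$ form the group $\SL_r(B,J)=\E_r(B,J)$, so $\cK_r$ is connected. It remains to see that $\pi_1\cK_{m-1}\to\pi_1\cK_m$ is onto.

Let $D=B\times_{B/J}B$, and let $\cK_r'$ be the kernel of the map $\cG_r(D)\to\cG_r(B)$ given by the first projection. The second projection maps $\cK'_r$ to $\cK_r$. This map is onto, since $(\cK_r)_n$ is generated by $\SL_r(B,J)$ and the conjugates of the $x_{ij}(a)$ with $a\in J[\Delta^n]$. It is bijective on vertices. Hence $\pi_1\cK_r'\to\pi_1\cK_r$ is onto.

The first projection is split, so Lemma~\ref{compare}(1) identifies $\pi_1\cK'_r$ with the kernel of $\K_2(r,D)\to\K_2(r,B)$. The ideal $0\times J$ lies in the Jacobson radical of $D$. By Theorem~\ref{steinberg}(3), the map $\pi_1\cK'_{m-1}\to\pi_1\cK_m'$ is onto, and the result follows.
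\end{proof}

\section{Divisibility over smooth affine algebras}\label{s:smooth}

In this section $X=\Spec A$ is a connected smooth affine variety of dimension $d$ over $k$, with function field $L$. We assume that $A$ satisfies $\Hc$ and that $d+c\le m$. We put $\mathbf S=\Sigma^\infty_{S^1}Q$; this spectrum is $m$-effective and $(m-1)$-connective. Our aim is to show that $\pi_i(\mathbf S/\ell)(X)=0$ for all primes $\ell$ and all $i\le2$.

\subsection{Primes different from the characteristic}

\begin{proposition}\label{ell}
Let $\ell\neq\operatorname{char}k$ be a prime, and let $E\in\SH(k)$ be $m$-effective and $0$-connective. Then $\pi_i(E/\ell)(X)=0$ for $i<0$. Consequently $\pi_i(\mathbf S/\ell)(X)=0$ for $i<m-1$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} By a theorem of Serre, adjoining $\sqrt{-1}$ does not change the cohomological dimension of a field that is not formally real. So if $Y$ is smooth of dimension $e$, the function fields of $X\times Y$ have cohomological dimension at most $d+e+c$. Likewise the residue fields of $X$ have bounded cohomological dimension, so the \'etale $\ell$-cohomological dimension of $X$ is finite. In the top degree, the trace from $X_{k(\sqrt{-1})}$ is surjective. Artin's vanishing theorem for affine varieties now gives $\cd_\ell X\le d+c\le m$.

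\textbf{Step 2.} Suppose that $E$ is given by a motive $M(m)[m]$, where $M$ is an effective $0$-connective motive with $\Z_{(\ell)}$-coefficients. Then $\pi_i(E/\ell)(X)=H^{m-i}(X,M(m)/\ell)$. We claim that for every effective $M$,
\[
H^*(X,M(m)/\ell)\cong H^*_{\text{\'et}}(X,M(m)/\ell).
\]
Both sides commute with direct sums. So by \cite{Bo} we may assume that $M$ is the motive of a smooth projective variety $Y$ of dimension $e$. By duality, the map is then a shift of the comparison map for $\Z/\ell(m+e)$ on $X\times Y$. The weight $m+e$ is at least the cohomological dimension of the function fields of $X\times Y$. Hence the map is an isomorphism, by the Bloch--Ogus theorem and the Beilinson--Lichtenbaum conjecture, proved by Rost and Voevodsky.

The \'etale sheafification of $M(m)/\ell$ is $M_{\text{\'et}}\otimes^{\mathbf L}\mu_\ell^{\otimes m}$. It lies in cohomological degrees at most $0$, so its cohomology on $X$ vanishes above degree $m$ by Step 1.

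\textbf{Step 3.} In general, (M1) reduces us to $E=\Gm^{\wedge m}\wedge Y_+$ with $Y$ smooth. The slices of $E$ are $m$-effective and $0$-connective. They are $H\Z$-modules \cite{Pe}, so after localization at $\ell$ they are motives \cite{HKO}. By Step 2, the maps
\[
\pi_i(f_{q+1}E/\ell)(X)\longrightarrow\pi_i(f_qE/\ell)(X)
\]
are onto for all $q$ and all $i<0$.

The spectrum $E/\ell$ lies in the thick subcategory generated by $\TT$-suspensions of smooth projective varieties, by Riou's appendix to \cite{LYZ}. So Levine's convergence theorem \cite{Le13} applies. It says that, for given $j$ and $q$, the map $\pi_j(f_{q'}E/\ell)(L)\to\pi_j(f_qE/\ell)(L)$ is zero for large $q'$. (The theorem requires a perfect base field of finite cohomological dimension. If $k$ is formally real, we apply it after base change to $L$.) By (M4), the map $\pi_i(f_qE/\ell)(X)\to\pi_i(E/\ell)(X)$ is zero for large $q$. Since it is also onto, its target vanishes. The assertion about $\mathbf S$ follows from (M3).
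\end{proof}

\subsection{The characteristic}
In this subsection $k$ has characteristic $p>0$.

\begin{lemma}\label{frob}
Let $F/k$ be a finitely generated field of transcendence degree $e\le3$, and let $E\in\SH(k)$ be $(e+1)$-effective. Then $(E/p)(F)=0$.
\end{lemma}

\begin{proof}
We first treat $F=k$. By (M2), it is enough to show that $p$ is invertible on $(\Gm\wedge G)(k)$ for every $S^1$-spectrum $G$. As $k$ is perfect, the Frobenius twist $Y\mapsto Y^{(p)}$ is an autoequivalence of the category of smooth $k$-schemes. The relative Frobenius extends by colimits to a natural map $\varphi_G:G\to G^{(p)}$ of $S^1$-spectra, compatible with smash products. For $x\in\pi_iG(k)$, naturality gives $\varphi_G\circ x=x^{(p)}$. So $\varphi_G$ is bijective on $\pi_*(-)(k)$.

Now $\varphi_{\Gm\wedge G}$ is the composite of $\varphi_{\Gm}\wedge1$ and $1\wedge\varphi_G$, in either order. Every spectrum is a Frobenius twist, so $\varphi_{\Gm}\wedge1$ is both injective and surjective on $\pi_*(\Gm\wedge G)(k)$. The endomorphism ring of $\Sigma^\infty_{S^1}\Gm$ is $\GW(k)$ \cite{Mo}. In it, $\varphi_{\Gm}$ is a form of rank $p$ defined over $\mathbb F_p$, so it differs from $p$ by an element of square zero. Thus $p$ is invertible.

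In general we use induction on $e$. The field $F$ has a smooth projective model $Y$ \cite{CP}. By Atiyah duality, $E(Y)=(E\wedge\mathrm{Th}(-T_Y))(k)$. The Thom spectrum is $(-e)$-effective, so $(E/p)(Y)=0$ by the first case. By purity, the coniveau filtration of $(E/p)(Y)$ has layers
\begin{equation}\label{coniveau}
\bigoplus_{y\in Y^{(a)}}(\TT^{-a}\wedge E/p)(k(y)).
\end{equation}
Those with $a\ge1$ vanish by induction. Hence the remaining layer $(E/p)(F)$ vanishes too.
\end{proof}

We also need the first slice of $\mathbf S$. After inverting $p$, much more is proved in \cite{ABH}; see \cite{BH} for recent work on motivic Eilenberg--Mac Lane spaces at the characteristic. We give a direct argument, modelled on the use of Hilbert schemes in \cite{BE}.

\begin{lemma}\label{slice}
In $\SH^{S^1}(k)$ one has $s_m\mathbf S\simeq\Z(m)[2m-1]$.
\end{lemma}

\begin{proof}
Call a map \emph{negligible} if its cofibre in $\SH^{S^1}(k)$ is $(m+1)$-effective. We have $\Sigma Q\simeq\TT^m$. By (M2), it suffices to find a negligible map $\TT^m\to\omega^\infty(\MGL\wedge\TT^m)$.

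For smooth $Y$, let $\cM(Y)$ be the stack whose $S$-points are finite syntomic $S$-schemes $Z$ with a map $u:Z\to Y$. It is a commutative monoid under disjoint union. Its group completion is motivically equivalent to $\omega^\infty(\MGL\wedge Y_+)$, naturally in $Y$ \cite[\S3]{EHKSY}. Let $\cN$ be the homotopy quotient of $\cM(\A^m)$ by $\cM(Q)$. This is the cofibre in commutative monoids, so the group completion $\cN^{\mathrm{gp}}$ is a model for $\omega^\infty(\MGL\wedge\TT^m)$.

Let $\cW\subset\cM(\A^m)$ be the open substack on which each geometric fibre of $Z$ has at most one point mapping to $0$, and $Z$ is \'etale at that point. Adding a disjoint point gives a cartesian square
\[
\begin{array}{ccc}
Q\times\cM(Q)&\longrightarrow&\A^m\times\cM(Q)\\
\big\downarrow&&\big\downarrow\\
\cM(Q)&\longrightarrow&\cW .
\end{array}
\]
After base change along $S\to\cW$, the right vertical map becomes an open subscheme of the \'etale locus of $Z\to S$. It has exactly one geometric point above each geometric point outside $\cM(Q)$. So we have a Nisnevich square, and hence a motivic pushout. Dividing by $\cM(Q)$, we see that the homotopy quotient of $\cW$ by $\cM(Q)$ is $\A^m/Q=\TT^m$.

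Next, the inclusion $\cW\subset\cM(\A^m)$ is negligible. To check this we may add an embedding of $Z$ in $\A^\infty$ to the data, which does not change the motivic homotopy types \cite[\S3]{EHKSY}. Then $\cM(\A^m)$ becomes a filtered union of smooth schemes, namely vector bundles over Hilbert schemes of finite local complete intersections. Such complete intersections are smoothable, so the universal family is generically \'etale. Vanishing of $u$ at one point imposes $m$ independent conditions, and vanishing at two points imposes $2m$. Hence the complement of $\cW$ has codimension at least $m+1$, and the claim follows from purity. Passing to homotopy quotients, we find that $\TT^m\to\cN$ is negligible. In particular, $\Sigma^\infty\cN$ is $m$-effective.

Finally, $\cN^{\mathrm{gp}}$ is the colimit of the spectra $\Sigma^{-j}\Sigma^\infty\mathrm B^j\cN$. The cofibre of $\Sigma\mathrm B^j\cN\to\mathrm B^{j+1}\cN$ is built from suspensions of the smash powers $(\mathrm B^j\cN)^{\wedge a}$ with $a\ge2$. By induction on $j$, these are stably $2m$-effective. So $\Sigma^\infty\cN\to\cN^{\mathrm{gp}}$ is negligible as well.
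\end{proof}

\begin{proposition}\label{p}
One has $\pi_i(\mathbf S/p)(X)=0$ for $i\le2$.
\end{proposition}

\begin{proof}
Let $E\in\SH(k)$ be $(m+1)$-effective and $(m-1)$-connective, and consider the layers \eqref{coniveau} for $X$. Those with $d-a\le3$ vanish by Lemma~\ref{frob}, since $m+1-a\ge d-a+1$. The others have no homotopy below degree $m-1-a\ge3$. So $\pi_i(E/p)(X)=0$ for $i\le2$. By (M1) and (M3), the same holds for $f_{m+1}\mathbf S$.

By Lemma~\ref{slice} and the theorem of Geisser--Levine \cite{GL},
\[
\pi_i(s_m\mathbf S/p)(X)=H^{m-1-i}_{\mathrm{Zar}}(X,\Omega^m_{\log}),
\]
and here $m-1-i\ge3$. If $d<m$, the sheaf is zero. If $d=m$, then $c=0$, so $k$ is algebraically closed. The sheaf $\Omega^m_{\log}$ is then the kernel of $1-C:\Omega^m_X\to\Omega^m_X$, where $C$ is the Cartier operator.

This map is onto on every affine open subset $V$. Indeed, regard $\Omega^m(V)$ as a finitely generated module over a polynomial ring, and filter it by degree. The operator $C$ divides degrees by $p$, up to a bounded error. So $\Omega^m(V)$ is a union of finite-dimensional $C$-stable subspaces, and $1-C$ is onto on each of them because $k$ is algebraically closed. As $X$ is affine, $\Omega^m_{\log}$ has no Zariski cohomology in degrees at least $2$.
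\end{proof}

\subsection{The power map}
We return to arbitrary characteristic.

\begin{theorem}\label{smooth}
Let $A$ be a smooth algebra satisfying $\Hc$, with $\dim A+c\le m$, or a localization of such an algebra. Then $\psi$ is bijective on $\pi_0\Sing Q(A)$ and on $U_1(A)$, and surjective on $U_2(A)$.
\end{theorem}

\begin{proof}
Passing to colimits and to components, we may assume that $X=\Spec A$ is as above. Since $2m-3-d\ge3$, Theorem~\ref{hi}(4) and (M5) give $\pi_i\Sing Q(A)=\pi_i\mathbf S(X)$ for $0\le i\le2$. By Propositions~\ref{ell} and~\ref{p}, these groups are uniquely divisible for $i\le1$ and divisible for $i=2$.

The map $\psi$ acts as $\frac N2h=N+\gamma$, where $\gamma=\frac N2(\langle-1\rangle-1)$. We have
\[
(\langle-1\rangle-1)^{j+1}=(-2)^j(\langle-1\rangle-1).
\]
This vanishes in $\GW(L)$ for large $j$, because $L$ is not formally real. By (M4), $\gamma$ acts nilpotently on $\pi_i\mathbf S(X)$. So $\psi$ divides a power of $N$ in the ring of endomorphisms generated by $\gamma$, and the theorem follows.
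\end{proof}

\section{The power map over singular affine algebras}\label{s:sing}

Let $k$ be a perfect field. By Lemma~\ref{compare}(2), $\psi$ acts on the groups $U_i(B)$ for every ind-smooth $k$-algebra $B$. It commutes with the maps in Proposition~\ref{mv}, since it acts on the whole square of loop spaces. To use this for a singular algebra, we lift a covering of its spectrum to an ambient ring.

\begin{lemma}\label{cover}
Let $(B,J)$ be a henselian pair and let $f\in B$. Put $S_1=\bigcup_{j\ge0}(f^j+J)$ and $S_2=1+fB+J$. These sets satisfy the hypothesis of Proposition~\ref{mv}. The ideals $JB_1$, $(f,J)B_2$ and $JB_{12}$ lie in the Jacobson radicals of $B_1$, $B_2$ and $B_{12}$.
\end{lemma}

\begin{proof}
Elements $s_1\in S_1$ and $s_2\in S_2$ are comaximal modulo $J$, hence in $B$. The assertions about $B_1$ and $B_2$ hold because $S_1+J=S_1$ and $S_2+(f,J)=S_2$.

For $B_{12}$ we must show that every $b\in s_1s_2+J$ becomes a unit. We have
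\[
B/(b,J)=B/(s_1,J)\times B/(s_2,J).
\]
The ring $B/(b)$ is henselian along $J$, so this decomposition lifts to $B/(b)=B/\mathfrak c_1\times B/\mathfrak c_2$, with $\mathfrak c_i+J=(s_i,J)$. Choose $s_i'\in\mathfrak c_i$ congruent to $s_i$ modulo $J$. Then $s'_i\in S_i$, and $s_1's_2'\in\mathfrak c_1\cap\mathfrak c_2=(b)$.
\end{proof}

\begin{theorem}\label{singular}
Let $B$ be an ind-smooth $k$-algebra and let $J$ be an ideal in its Jacobson radical. Suppose that $A=B/J$ satisfies $\Hc$ and that $\dim A+c\le m$. Then $\psi$ is surjective on $U_1(B)$.
\end{theorem}

\begin{proof}
We use induction on $\dim A$, starting with the zero ring. By Proposition~\ref{radical}, we may henselize $B$ along $J$. We may also assume that $A$ is reduced. As $k$ is perfect, there is an $f\in B$ such that $A_f$ is smooth and $\dim A/(f)<\dim A$.

Form $B_1,B_2,B_{12}$ as in Lemma~\ref{cover}, and let $A_1,A_2,A_{12}$ be their quotients by $J$. Then $A_1=A_f$, and $A_{12}$ is a localization of $A_f$. Proposition~\ref{mv} gives a $\psi$-equivariant exact sequence
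\[
U_2(B_{12})\xrightarrow{\ \partial\ }U_1(B)\longrightarrow U_1(B_1)\times_{U_1(B_{12})}U_1(B_2)\longrightarrow1 .
\]
It is enough to show that $\psi$ is onto on the fibre product and on the image of $\partial$.

By Lemma~\ref{cover} and Proposition~\ref{radical}, we have $U_1(B_1)=U_1(A_1)$ and $U_1(B_{12})=U_1(A_{12})$. So $\psi$ is bijective on these two groups, by Theorem~\ref{smooth}. It is onto on $U_1(B_2)$ by induction, since $B_2/(f,J)=A/(f)$. Hence it is onto on the fibre product.

Now compare with the sequence of Proposition~\ref{mv} for $A$. Since $U_1(B)\to U_1(A)$ is injective, $\partial$ vanishes on the kernel of $U_2(B_{12})\to U_2(A_{12})$. The latter map is onto by Proposition~\ref{radical}. It is $\psi$-equivariant, because both rings are ind-smooth. So the image of $\partial$ is an equivariant quotient of $U_2(A_{12})$, on which $\psi$ is onto by Theorem~\ref{smooth}.
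\end{proof}

\section{Injective stability for relative $\mathrm{K_1Sp}$-groups}\label{s:main}

Let $\iota$ generate $\widetilde H^{2m-1}(Q,\Z(m))\cong\Z$. We recall a standard description of the top Chern class. A pointed map $\beta:Y\to\SL_m$ is the clutching function of a bundle $\xi_\beta$ on $\Sigma Y$. The Euler class of $\xi_\beta$ is the suspension of the pullback of $\iota$, that is,
\begin{equation}\label{euler}
c_m(\xi_\beta)=\pm(\rho\beta)^*\iota\quad\text{in }\widetilde H^{2m}(\Sigma Y,\Z(m))=\widetilde H^{2m-1}(Y,\Z(m)).
\end{equation}
The following lemma is a variant of the completion results for factorial rows in \cite{Su77,BCR,Sy}.

\begin{lemma}\label{lift}
In the pointed motivic homotopy category over a perfect field, $\psi$ factors through $\rho:\rS(m)\to Q$.
\end{lemma}

\begin{proof}
The quadric $\sum v_iw_i=1$ is equivalent to $Q$. Over it, Suslin's theorem \cite{Su77} gives a matrix $\beta\in\SL_m$ with first row $(v_1^{(m-1)!},v_2,\dots,v_m)$. We may normalize $\beta$ to be the identity at the base point. This settles the linear case.

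Let $m$ be even. The hyperbolic embedding turns $\beta$ into a map $Q\to\Sp_{2m}$. Consider the fibre sequences $\Sp_{2j-2}\to\Sp_{2j}\to\A^{2j}\setminus0$. For $2j>m$, every pointed map $Q\to\A^{2j}\setminus0$ is null, by connectivity. So our map lifts to some $\sigma:Q\to\Sp_m$.

The bundle $\xi_\sigma$ is stably equivalent to $\xi_\beta\oplus\xi_\beta^\vee$. Products vanish on a suspension and $m$ is even, so $c_m(\xi_\sigma)=2c_m(\xi_\beta)$. By \eqref{euler}, the class $g\in\GW(k)$ of $\rho\sigma$ has rank $2(m-1)!$. Therefore $gh=2(m-1)!\,h$, which is the class of $\psi$. Thus $\psi=\rho\circ\sigma\circ h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For (1)--(3), the hypotheses persist when the size of the matrices grows. By Lemma~\ref{double}, it suffices to prove that
\[
\rS(m',R)\cap\E(m,R)=\E(m',R)
\]
in two cases: when $m\ge d+3$, and when $R$ satisfies $\Hc$ and $m\ge d+c$. Let $B$ be an ambient ring of $R$, taken over $\Z$ in the first case and over $k$ in the second. By \eqref{ambient} and \eqref{les}, we must show that
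\[
\rho:\pi_1\Sing\rS(m)(B)\longrightarrow\pi_1\Sing Q(B)
\]
is onto.

In the first case, Lemma~\ref{compare}(1) gives an exact sequence
\[
\K_2(m-1,R)\to\K_2(m,R)\to U_1(R)\to\frac{\SL_{m-1}(R)}{\E_{m-1}(R)}\to\frac{\SL_m(R)}{\E_m(R)} .
\]
So $U_1(R)$ is trivial, by Theorem~\ref{steinberg}(4). By Proposition~\ref{radical} and Lemma~\ref{compare}(3), so is $\pi_1\Sing Q(B)$. This proves (1).

In the second case, Lemma~\ref{lift} and Theorem~\ref{hi}(4) show that the image of $\rho$ contains the image of $\psi$. This holds for smooth algebras, and hence for their filtered colimit $B$. By Theorem~\ref{singular}, $\psi$ is onto. This proves (2) and (3).

For (4) we adapt the patching argument of \cite[\S8]{BC}. By Lemma~\ref{double}, we may assume that $I=R$. Let $A=R[T,T^{-1}]$, and let $\alpha\in\Sp_{2n}(A)$ be stably elementary. The localization $R\langle T\rangle$ of $R[T]$ at the monic polynomials has dimension $d$. By (1), $\alpha$ is elementary over $A_g$ for some monic $g\in R[T]$.

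Put $S=T^{-1}$ and $g^*=S^{\deg g}g\in1+SR[S]$. Then $S$ and $g^*$ are comaximal in $R[S]$, and $A_g=R[S]_{Sg^*}$. By \cite[Lemma 3.7]{Ko}, over $A_g$ we can write $\alpha=\varepsilon_2\varepsilon_1$, with $\varepsilon_1\in\ESp_{2n}(A)$ and $\varepsilon_2\in\ESp_{2n}(R[S]_{g^*})$. The matrices $\alpha\varepsilon_1^{-1}$ and $\varepsilon_2$ patch to a matrix $\beta\in\Sp_{2n}(R[S])$. It is stably elementary over $A$, and so it is elementary over $R\langle S\rangle$ by (1). A symplectic matrix over $R[S]$ that becomes elementary after inverting a monic polynomial is elementary \cite[Theorem 3.10]{Ko}. Hence $\beta$ is elementary, and so is $\alpha$.
\end{proof}

\section{Optimality of the bounds}\label{s:sharp}

Let $\ell$ be a prime dividing $m-1$, and put $K=\mathbb C(x_1)$ and $F=K(x_2,x_3)$. Following Mohan Kumar \cite{MK}, define homogeneous polynomials over $K$ by
\[
g_0=T_0,\qquad g_i=g_{i-1}^{\,\ell}-x_1T_i^{\,\ell^i}.
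\]
Let $X\subset\PP^{m-2}_K$ be the complement of the hypersurface $g_{m-2}=0$. It is smooth and affine, and it has the rational point $P=(1:0:\dots:0)$.

In an extension of $K$ of degree prime to $\ell$, the element $x_1$ is not an $\ell$-th power, so $g_{m-2}$ has no nontrivial zero there. Hence all closed points of the hypersurface have degree divisible by $\ell$. The degree modulo $\ell$ is therefore well defined on $\mathrm{CH}^{m-2}(X)$, and
\begin{equation}\label{point}
[P]\notin(m-1)\,\mathrm{CH}^{m-2}(X).
\end{equation}

\begin{lemma}\label{chern}
The Chern class $c_m:\K_2(X_F)\to H^{2m-2}(X_F,\Z(m))$ is not onto.
\end{lemma}

\begin{proof}
For a neighbourhood $V$ of $0$ in an affine line, there is a boundary map $\PP^1\simeq V/(V\setminus0)\to S^1\wedge(V\setminus0)_+$. Use it at $x_3=0$ and then at $x_2=0$. For every pointed motivic space $\mathcal Y$ over $K$, we obtain a natural map
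\[
\delta:[S^2\wedge(X_F)_+,\mathcal Y]\longrightarrow[\PP^1\wedge\PP^1\wedge X_+,\mathcal Y].
\]
For $\mathcal Y=K(\Z(m),2m)$ it is the double residue $H^{2m-2}(X_F,\Z(m))\to\mathrm{CH}^{m-2}(X)$. This sends $[P]\cup\{x_2,x_3\}$ to $\pm[P]$.

For $\mathcal Y=\mathrm{BGL}$, it sends $\xi\in\K_2(X_F)$ to a class $\eta\,(L_1-1)(L_2-1)$ in $\K_0(X\times\PP^1\times\PP^1)$. Here $\eta\in\K_0(X)$, and $L_1,L_2$ are the pullbacks of $\mathcal O(1)$. Put $h_i=c_1(L_i)$, so that $h_i^2=0$. If $\eta$ is a line bundle with first Chern class $a$, the total Chern class of this product is
\[
\frac{(1+a+h_1+h_2)(1+a)}{(1+a+h_1)(1+a+h_2)}=1-\frac{h_1h_2}{(1+a)^2}.
\]
Its component of degree $m$ is $(-1)^{m-1}(m-1)a^{m-2}h_1h_2$. By the splitting principle, in general
\[
\delta(c_m(\xi))=\pm(m-1)\,\nu_{m-2}(\eta),
\]
where $\nu_{m-2}(\eta)$ is the power sum of the Chern roots. This is an integral polynomial in the Chern classes of $\eta$. By \eqref{point}, the class $[P]\cup\{x_2,x_3\}$ is not in the image of $c_m$.
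\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Take $m=2n+2$ or $m=r+1$, and let $A=\mathcal O(X_F)$. The map $\iota:Q\to K(\Z(m),2m-1)$ induces the surjection $\mathbf K^{MW}_m\to\mathbf K^M_m$ on $\underline\pi_{m-1}$. So its fibre has no homotopy sheaves below degree $m-1$. As $\dim A=m-2$, the map
\[
\iota:\pi_1\Sing Q(A)\longrightarrow H^{2m-2}(X_F,\Z(m))
\]
is onto. By \eqref{euler}, it takes the image of $\pi_1\Sing\SL_m(A)$ into the image of $c_m$. By Lemma~\ref{chern}, the map $\rho$ in \eqref{les} is not onto for $\SL_m$, and hence not for its subgroup $\Sp_m$. So there is a matrix $\alpha\in\rS(m',A)\cap\E(m,A)$ outside $\E(m',A)$.

The ring $A$ is a filtered colimit of smooth affine algebras of dimension $(m-2)+(3-c)$ over $\mathbb C(x_1,\dots,x_c)$. The matrix $\alpha$ and its elementary factorization in size $m$ are defined over one of them, which we take for $R$. Its dimension is $d=m+1-c$, as required.
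\end{proof}

\section{Application: stably free modules over singular algebras}\label{s:app}

For a ring $A$, put $W(A)=\Um_m(A)/\E_m(A)$. We use three properties of this set.

First, $W(A)=W(A/J)$ if $J$ lies in the Jacobson radical. To see this, it suffices to change one entry of a row $v$, say $v_1$, by an element $j\in J$. If $\sum v_iw_i=1$, then $v_1+j\equiv uv_1$ modulo the other entries, where $u=1+jw_1^2v_1$. By Whitehead's lemma the unit $u$ can be moved to the second entry. There it can be removed, since $u\equiv1$ modulo $v_1$.

Second, $W(B)=\pi_0\Sing Q(B)$ if $B$ is ind-smooth, by Theorem~\ref{hi}(1) and (2).

Third, if $A$ is Noetherian of dimension at most $2m-4$, then $W(A)$ is the universal weak Mennicke symbol group, and so it is an abelian group, functorially in $A$ \cite[Theorem 4.1]{vdK89}. Fix $v_2,\dots,v_m$ and write $[a]$ for the class of $(a,v_2,\dots,v_m)$. By \cite[Lemma 3.5]{vdK89}, we have $[a^2]+[b]=[a^2b]$, and $[a]+[-b]=0$ if $ab\equiv1$ modulo $(v_2,\dots,v_m)$. It follows that $[a^2]=[a]+[-a]$, and then that
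\[
[\psi(v)]=\tfrac N2\bigl([v]+[(v_1,-v_2,v_3,\dots,v_m)]\bigr).
\]
Changing the sign of $v_2$ preserves the defining relations of the group. Hence $\psi$ is a group endomorphism of $W(A)$.

\begin{proof}[Proof of Theorem~\ref{completion}]
By Lemma~\ref{double}, we may assume that $I=R$. We claim that $\psi$ is onto on $W(A)$ whenever $A$ satisfies $\Hc$ and $\dim A+c\le m$. We use induction on $\dim A$. We may assume that $A$ is reduced. Choose an ambient ring $B$, and keep the notation of the proof of Theorem~\ref{singular}.

By the first two properties, the homomorphism
\[
W(A)\longrightarrow W(A_1)\times_{W(A_{12})}W(A_2)
\]
is identified with the corresponding map of the sets $\pi_0\Sing Q$ for $B,B_1,B_2,B_{12}$. By Theorem~\ref{hi}(4), the spaces $\Sing Q$ of these four rings form a homotopy cartesian square. So the homomorphism is onto, and its kernel is a $\psi$-equivariant image of $U_1(B_{12})=U_1(A_{12})$.

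By Theorem~\ref{smooth}, $\psi$ is bijective on $U_1(A_{12})$, $W(A_1)$ and $W(A_{12})$. It is onto on $W(A_2)=W(A/(f))$ by induction. Thus it is onto on the kernel and on the target of the homomorphism, and the claim follows.

Now let $B$ be an ambient ring of $R$. By the claim and Lemma~\ref{lift}, every component of $\Sing Q(B)$ meets the orbit of $e_1$ under $\Sing\rS(m)(B)$. This orbit is a union of components, so $\Um_m(B)=e_1\rS(m,B)$. Unimodular rows over $R$ lift to $B$, and hence $\Um_m(R)=e_1\rS(m,R)$. If $c=0$ and $d\ge6$, this holds for all $m\ge d$. The assertion on stably free modules follows by cancelling one free summand at a time.
\end{proof}

\end{document}
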